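\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\SO}{{\rm{SO}}}
\newcommand{\SU}{{\rm{SU}}}
\newcommand{\Sp}{{\rm{Sp}}}
\newcommand{\diag}{{\rm{diag}}}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{table}{section}

\begin{document}
\title[$3$-Sasakian manifolds without extra symmetries]
{An index theorem for Killing fields and $3$-Sasakian manifolds without extra symmetries}
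\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
An index theorem is proved for the Killing fields of anti-self-dual Einstein
orbifolds with cyclic and dihedral singularities. It is applied to a family of
hyperk\"ahler quotients built from Hitchin's orbifold metrics. The result is
that there are compact simply connected $3$-Sasakian $7$-manifolds, of
infinitely many homotopy types, whose only Killing fields are the linear
combinations of the three Reeb fields. The cones over these manifolds are
isolated symplectic singularities with trivial local fundamental group and no
continuous symmetry preserving both the grading and the symplectic form.
\end{abstract}
\maketitle

\section{Introduction}

Unless stated otherwise, an orbifold $M$ will be compact, connected, oriented,
Riemannian and of dimension four. Near a point $p$ it is modelled on
$\RR^4/\Gamma_p$, where $\Gamma_p \subset \SO(4)$ is finite but need not act
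freely on $S^3$. We write $\Lambda^2 = \Lambda^2_+ \oplus \Lambda^2_-$ for the
splitting given by the Hodge star, $R$ for the scalar curvature, and $\fg(M)$
for the Lie algebra of Killing fields.

\begin{definition}{\em
An orbifold is called {\em positive} if it is Einstein, with $R>0$ and
$\mathcal{W}^+ = 0$.}
\end{definition}

By a theorem of Hitchin and Friedrich-Kurke \cite{Hit81, FK}, the only positive
manifolds are $S^4$ and $\overline{\CP}^2$. One proof begins with an index
formula which forces $\fg(M)$ to be large \cite[Theorem 13.30]{Besse}. Positive
orbifolds are far more plentiful, and much of their interest comes from the
following notion.

\begin{definition}{\em
A compact Riemannian manifold $\cS$ is {\em $3$-Sasakian} if its metric cone is
hyperk\"ahler. The three Reeb fields then generate a locally free isometric
action of $\Sp(1)$ on $\cS$. An {\em extra symmetry} of $\cS$ is a nonzero
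Killing field which commutes with this action.}
\end{definition}

These manifolds are Einstein. If $\dim \cS = 7$, then $M = \cS/\Sp(1)$ is a
positive orbifold, and the extra symmetries of $\cS$ correspond to the nonzero
elements of $\fg(M)$. Conversely, if $M$ is positive and every $\Gamma_p$ acts
faithfully on $\Lambda^2_+$, then the frame bundle of $\Lambda^2_+$ is a smooth
$3$-Sasakian manifold. We refer to \cite[Chapter 13]{BG08} for these facts.

The classification of simply connected $3$-Sasakian $7$-manifolds is a
long-standing problem, see \cite{BG99}. Quotient constructions
\cite{GL, BGM} led Boyer-Galicki-Mann-Rees to toric examples with arbitrary
second Betti number \cite{BGMR}, and the toric case was classified by Bielawski
and by Calderbank-Singer \cite{Bie, CS}. Hitchin found positive orbifolds with
an $\SO(3)$ symmetry \cite{Hit96}, and Grove-Wilking-Ziller identified the
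associated smooth $7$-manifolds \cite{GWZ}. Boyer-Galicki-Piccinni constructed
positive orbifolds with a single Killing field, but the $7$-dimensional spaces
they obtain are orbifolds \cite{BGP}. To our knowledge, every simply connected
$3$-Sasakian $7$-manifold found so far has extra symmetries, and it has been
open whether this is always so. When all $\Sp(1)$-orbits have the same type,
the answer is yes by Hitchin's theorem. The corresponding statement in higher
dimensions is part of the LeBrun-Salamon conjecture \cite{LS}; see \cite{HLW}
for recent work.

In this paper we show that the answer in general is no. Simple connectivity is
the main point, since extra symmetries are easily destroyed by passing to a
finite quotient.

\subsection{Group actions}
An element of $\SO(4)$ will be called a {\em reflection} if it is conjugate to
$\diag(1,1,-1,-1)$, and {\em isolated} if it fixes only the origin.

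\begin{definition}{\em
An orbifold is {\em admissible} if every nontrivial element of every $\Gamma_p$
is either a reflection or isolated.}
\end{definition}

The following groups will occur. Here $k$ is odd and $q$ is prime to $k$.
\begin{itemize}
\item Cyclic of type $(k;q)$: the group generated by
\begin{align}
(z_1,z_2) \mapsto (e^{2\pi i/k} z_1, e^{2 \pi i q/k} z_2),
\end{align}
with the complex orientation on $\CC^2$. This generator rotates
$\Lambda^2_{\pm}$ through the angle $2\pi(1 \pm q)/k$.
\item Dihedral of type $(k;q)$: a dihedral group of order $2k$ consisting of a
cyclic group of type $(k;q)$ and $k$ reflections.
\end{itemize}
The types $(k;q)$ and $(k;q')$ are conjugate in $\SO(4)$ exactly when
$q' \equiv q^{\pm 1}$ mod $k$. Reversing the orientation replaces $q$ by $-q$.

\subsection{Orbifold index theorems}
Let $\Sb_{\pm}$ be the locally defined spinor bundles. For $m \geq 0$, the
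twisted Dirac operator
\begin{align}
D_m : \Gamma(\Sb_+ \otimes S^{2m+1}\Sb_+) \longrightarrow
\Gamma(\Sb_- \otimes S^{2m+1}\Sb_+)
\end{align}
is globally defined on any orbifold, and we denote its index by $Ind_m(M)$. Put
\begin{align}
V(M) = \int_M p_1(\Lambda^2_+) = 2 \chi_{orb}(M) + 3 \tau_{orb}(M).
\end{align}
The pairs $(p,\gamma)$, where $\gamma \in \Gamma_p$ is a reflection taken up to
conjugacy, form a two-dimensional orbifold immersed in $M$. Let $A(M)$ be the
integral over it of the sum of the Euler forms of its tangent and normal
bundles. We normalize this so that $A(Y/\iota) = \chi(F) + F \cdot F$ when
$\iota$ is an involution of a manifold $Y$ whose fixed set is a surface $F$.

\begin{theorem}
\label{index}
Let $M$ be an admissible orbifold. Then
\begin{align}
\label{i1}
Ind_1(M) - 2\, Ind_0(M) &= 2 V(M) - A(M) + \sum_p \alpha(\Gamma_p),\\
\label{i2}
Ind_2(M) - 3\, Ind_0(M) &= 8 V(M) + \sum_p \beta(\Gamma_p),
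\end{align}
where $\alpha$ and $\beta$ depend only on the oriented conjugacy class of the
group, and vanish if it has no isolated elements. For cyclic groups of odd
order $k$,
\begin{align}
\label{cplus}
\alpha(k;2) &= 1 - \frac{9}{k} \quad (k \geq 5), &
\beta(k;2) &= 4 - \frac{36}{k} \quad (k \geq 7),\\
\label{cminus}
\alpha(k;-2) &= -1 + \frac{1}{k} \quad (k \geq 3), &
\beta(k;-2) &= -2 + \frac{4}{k} \quad (k \geq 9).
\end{align}
For a dihedral group of type $(k;q)$, the values are half of the cyclic ones.
If $M$ is positive, then $Ind_0(M) = 1$, $Ind_1(M) = \dim \fg(M)$ and
$A(M) \geq 0$.
\end{theorem}

The method of proof is that of Viaclovsky \cite{Via}. Kawasaki's theorem
\cite{Kaw} shows that the correction terms are local, and their values are then
read off from examples, among them the quotients of $S^4$. For the
anti-self-dual deformation complex, Lock-Viaclovsky extended this method to all
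cyclic groups and treated singularities along a surface \cite{LV15, LV13}. The
use of weighted projective planes as test cases is taken from their work.

\subsection{$3$-Sasakian manifolds}
The main result is the following:

\begin{theorem}
\label{main}
For each $n \geq 1$ with $n \not\equiv 2$ {\em mod} $3$, there is a compact simply
connected $3$-Sasakian $7$-manifold $\cS_n$ with no extra symmetries. The
identity component of its isometry group is $\SO(3)$. The positive orbifold
$M_n = \cS_n/\SO(3)$ has trivial orbifold fundamental group and finite isometry
group.
\end{theorem}

The manifolds are defined in Section \ref{quot}. The first one, $\cS_1$, is a
$3$-Sasakian reduction of the round sphere $S^{23}$ by
${\rm{U}}(1) \times \SU(2)$. Their simple connectivity is deduced from
\eqref{i1}, by showing that the index would take an impossible value on a
nontrivial cover of $M_n$. Formula \eqref{i2} then distinguishes them:

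\begin{theorem}
\label{types}
If $n \geq 4$, then
\begin{align}
V(M_n) = \frac{10n+7}{4(2n+1)(4n+1)},
\end{align}
and $H^4(\cS_n;\ZZ)$ has $p$-torsion for each prime $p \geq 7$ dividing $10n+7$.
In particular, the $\cS_n$ realize infinitely many homotopy types.
\end{theorem}

Beauville asked for isolated symplectic singularities with trivial local
fundamental group other than the closures of minimal nilpotent orbits
\cite{Bea}. Examples were given in \cite{BBFJLS, Nam, BLSS}. Like the minimal
orbits, they carry nontrivial Hamiltonian torus actions. The cones over the
$\cS_n$ are of a different kind:

\begin{corollary}
\label{sympl}
There are infinitely many isolated conical symplectic singularities of complex
dimension four with trivial local fundamental group, on which no nonzero
holomorphic vector field preserves the symplectic form and commutes with the
conical $\CC^*$-action.
\end{corollary}

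\subsection{Questions}
The construction leaves several points open.
\begin{enumerate}
\item What is the full cohomology ring of $\cS_n$? Can a simply connected
$3$-Sasakian $7$-manifold without extra symmetries have arbitrarily large $b_2$?

\vspace{2mm}
\item Are there such manifolds in every dimension $4d+3 \geq 11$?

\vspace{2mm}
\item Does every positive orbifold with only isolated singularities and trivial
orbifold fundamental group have a Killing field?
\end{enumerate}

\section{Hyperk\"ahler quotients}
\label{quot}

We begin with a standard formula. Let $\Sigma$ be a locally oriented surface in
a positive orbifold, and let $\omega_\Sigma$ be the self-dual part of its area
form. The complement $\omega_\Sigma^\perp \subset \Lambda^2_+$, with its
projected connection, is the tensor product of the tangent and normal line
bundles of $\Sigma$. The curvature operator of $\Lambda^2_+$ is $R/12$ times
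the identity. Hence the Euler forms satisfy
\begin{align}
\label{euler}
e(T\Sigma) + e(N\Sigma) = \frac{R}{24\pi}\, dA
\quad \mbox{ if $\omega_\Sigma$ is parallel along $\Sigma$.}
\end{align}

Next, let $Y$ be a hyperk\"ahler cone with radial function $r$, carrying a
triholomorphic action of $\SU(2)$ which preserves $r$. The group
$G = \SU(2) \times \Sp(1)$ acts on $Y$, and we identify the Lie algebra of each
factor with ${\rm{Im}}\, \HH$. For $z \in Y$, define a $3 \times 3$ matrix
$\mu(z)$ by
\begin{align}
\langle \mu(z)\xi, \eta \rangle = - g(\xi_Y, \eta_Y),
\qquad \xi \in \mathfrak{su}(2), \ \eta \in \mathfrak{sp}(1).
\end{align}
Up to a constant, this is the hyperk\"ahler moment map \cite{BGM}. It is
additive for products of cones, and
$\mu((u,v)z) = {\rm{Ad}}_v \, \mu(z) \, {\rm{Ad}}_u^{-1}$. Moreover,
\begin{align}
\label{fixed}
\mu(z)\xi = r^2 \eta \quad \mbox{ if $(\xi,\eta)$ fixes $z$.}
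\end{align}
We will use three cones.

The first is $\HH$, with $(u,v) w = u w v^{-1}$. By \eqref{fixed},
$\mu(w) = |w|^2 {\rm{Ad}}_{w}^{-1}$ for $w \neq 0$.

The second is $\HH^2$, the real form of $S^3\CC^2 \otimes \CC^2$. The element
$(e^{i\phi}, e^{i\psi})$ rotates four orthogonal planes through the angles
\begin{align}
\label{angles}
\psi \pm \phi, \quad \psi \pm 3\phi.
\end{align}
We call a nonzero vector {\em axial} if it is fixed by a conjugate of the circle
$(e^{i\phi},e^{i\phi})$, and {\em extremal} if it is fixed by a conjugate of
$(e^{i\phi},e^{3i\phi})$. The unit vectors of each kind form a single
$G$-orbit.

Under the diagonal $\SU(2)$ we have $\HH^2 = S^2_0(\RR^3) \oplus \RR^3$. Let
$\Pi$ be the plane of diagonal matrices in the first summand. It is fixed by
$(i,i)$ and $(j,j)$, so $\mu$ is diagonal on $\Pi$. For each coordinate axis
$a$, the plane $\Pi$ is the orthogonal sum of an axial line and an extremal
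line, lying in different planes of the decomposition \eqref{angles} for that
axis. By \eqref{fixed}, $\mu_{aa}$ takes the values $1$ and $-3$ on their unit
vectors. So on the unit circle $\mu_{aa} = -1 + 2\cos 2t_a$, where $t_a$ is the
angle to the axial line. The three axial lines meet at angles $2\pi/3$.
Therefore the values of $\mu$ on the unit circle of $\Pi$ are the matrices
\begin{align}
\label{circle}
-\diag(\lambda_1,\lambda_2,\lambda_3), \qquad
\sum_a \lambda_a = 3, \quad \sum_{a<b}\lambda_a\lambda_b = 0.
\end{align}
The axial vectors give the permutations of $\lambda = (2,2,-1)$, and the
extremal vectors give those of $(3,0,0)$. In particular, $\det \mu > 0$ at
every axial vector, and $\mu$ has rank one at every extremal vector.

The third cone comes from Hitchin's metrics. For each $n \geq 1$ there is an
$\SO(3)$-invariant positive orbifold $O_n$, whose underlying space is
$\overline{\CP}^2$ with the linear action, and which has cone angle $2\pi/n$
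along $\RP^2$ and is smooth elsewhere; see \cite{Hit96} and
\cite[Section 12]{GWZ}. For $n=1$ this is the Fubini-Study metric. The frame
bundle of $\Lambda^2_+$ over $O_n$ is a smooth $3$-Sasakian manifold. Let $X$
be the cone over it, without its vertex. The group $G$ acts on $X$ through
$\SO(3) \times \SO(3)$.

The singular $\SO(3)$-orbits in $O_n$ are $\RP^2$ and the invariant conic. Let
$\rho_\theta$ denote rotation through $\theta$ about the first axis, and $J$ a
half-turn about the second. Up to conjugacy, the stabilizer of $x \in X$ in
$\SO(3) \times \SO(3)$ is as follows.
\begin{itemize}
\item[(a)] Over a principal orbit, it is generated by $(J,J)$.
\item[(b)] Over the conic, it is $\{(\rho_\theta,\rho_\theta)\}$. Indeed, the
tangent and normal weights are $1$ and $-2$ in our orientation.
\item[(c)] Over $\RP^2$, it is generated by $(J,J)$ and the circle
$\{(\rho_{n\theta},\rho_{(n+1)\theta})\}$. In the orbifold chart, this circle
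rotates the tangent and normal planes of $\RP^2$ through $n\theta$ and $\theta$.
\end{itemize}

\begin{lemma}
\label{rank}
Over the conic, $\det \mu > 0$. Over $\RP^2$, the matrix $\mu$ has rank one,
and $\mu$ makes this part of $X$ a circle bundle over the set of matrices of
rank one. If $c>0$, then $(\rho_a,\rho_b)$ rotates the fiber over
$\diag(-c,0,0)$ through the angle $(n+1)a + nb$. If this element fixes the
fiber, it acts on the tangent space of $O_n$ with rotation angles $\pm a$ and
$\pm(a+b)$.
\end{lemma}
\begin{proof}
In case (b), equivariance and \eqref{fixed} show that $\mu/r^2$ is the identity
on the first axis, and a multiple $t$ of a rotation on the perpendicular plane.
Now $\mu/r^2$ is, up to sign, the connection form of $\Lambda^2_+$ evaluated on
the lifted Killing fields. If $t=0$, the invariant form $\omega_C$ would
therefore be parallel along the conic $C$. This contradicts \eqref{euler},
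because $\chi(C) + C\cdot C = 2 - 4 < 0$.

In case (c), the weights $n$ and $n+1$ are different, so $\mu$ vanishes on the
perpendicular plane, and it has rank one by \eqref{fixed}. The group
$\RR_+ \times \SO(3) \times \SO(3)$ is transitive both on this part of $X$ and
on the matrices of rank one. The stabilizer of $\diag(-c,0,0)$ is generated by
$(J,J)$ and the torus $\{(\rho_a,\rho_b)\}$. So the fiber is the quotient of
this torus by the circle $\{(\rho_{n\theta},\rho_{-(n+1)\theta})\}$, and the
remaining statements follow from (c).
\end{proof}

From now on we assume that $3$ does not divide $n+1$. We write points of
$Y = X \times \HH^2 \times \HH$ as $z = (x,y,w)$, and set
\begin{align}
\label{level}
\hat{\cS} = \{ z \in Y \ | \ r(z) = 1, \ \mu(x) + \mu(y) + \mu(w) = 0\}/\SU(2).
\end{align}

\begin{proposition}
\label{smooth}
The group $\SU(2)$ acts freely on the level set in \eqref{level}, and this set
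is compact. Each component of $\hat{\cS}$ is a smooth $3$-Sasakian
$7$-manifold.
\end{proposition}
\begin{proof}
Suppose that $\mu$ vanishes at a point of a hyperk\"ahler cone where $\SU(2)$
acts locally freely. By equivariance of the moment map, the radial direction
and an orthogonal basis of the tangent space to the orbit then span four
mutually orthogonal quaternionic lines. So the cone has real dimension at least
$16$.

The action is locally free on $X \times \HH$ and on
$(\HH^2 \times \HH) \setminus \{0\}$, both of which have dimension $12$. The
first case shows that $y \neq 0$ on the level set. The second shows that no
solutions are gained by adding the vertex to $X$, so the level set is compact.

A nontrivial element of $\SU(2)$ fixing $y \neq 0$ has order $3$, by
\eqref{angles}. By (a)--(c), an element fixing $x$ has image in $\SO(3)$ of
order dividing $n+1$. Hence the action is free. The hyperk\"ahler quotient is
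thus a smooth cone of dimension $20 - 12 = 8$, with link $\hat{\cS}$
\cite{BGM}.
\end{proof}

The element $(-1,-1)$ acts trivially on $Y$, so $\Sp(1)$ acts on $\hat{\cS}$
through $\SO(3)$. The local group of $\hat{\cS}/\SO(3)$ at the image of $z$ is
the stabilizer of $z$ in $G/\{\pm(1,1)\}$. By Proposition \ref{smooth}, the
projection $(u,v) \mapsto {\rm{Ad}}_v$ embeds it in $\SO(3)$, and this
embedding is its action on $\Lambda^2_+$. In particular, every involution in a
local group is a reflection.

\begin{table}[t]
\caption{The local groups of $M_n$.}
\label{groups}
\begin{tabular}{l l l}
\hline
Point & Group & Type \\
\hline
$p_0$ & dihedral of order $2(4n+1)$ & $(4n+1;2)$ \\
$p_+$, $p_-$ & dihedral of order $2(2n+1)$ & $(2n+1;-2)$ \\
all others & $1$, $\ZZ_2$ or $\ZZ_2 \times \ZZ_2$ & no isolated elements \\
\hline
\end{tabular}
\end{table}

\begin{proposition}
\label{local}
There are exactly three points $p_0, p_+, p_-$ of $\hat{\cS}/\SO(3)$ whose
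local group contains an element of order at least three. Their groups are given
in Table~\ref{groups}, and they lie in the same connected component.
\end{proposition}
\begin{proof}
\end{proof}
\begin{proof}
Let $(u,v)$ fix $z=(x,y,w)$, with ${\rm{Ad}}_v$ of order at least three. By
(a), $x$ lies over a singular orbit, so $\det \mu(x) \geq 0$ by Lemma
\ref{rank}. Conjugate $(u,v)$ to $(e^{i\phi},e^{i\psi})$. If two of the angles
\eqref{angles} were zero, then $4\psi$ would be zero mod $2\pi$, which is
excluded. So $y$ lies in one of the four planes, and is axial or extremal.

Suppose first that $w = 0$. Then $\mu(y) = -\mu(x)$ has nonpositive
determinant. Hence $y$ is extremal, $\mu(x)$ has rank one, and $x$ lies over
$\RP^2$. Using $G$ and scaling, we may take $y$ to be a given vector fixed by
the circle $(e^{i\phi},e^{3i\phi})$. The possible $x$ then form the fiber of
$\mu$ over some $\diag(-c,0,0)$. Putting $\theta = 2\phi$, the circle rotates
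this fiber through
\begin{align}
(n+1)\theta + 3n\theta = (4n+1)\theta.
\end{align}
It is therefore transitive on the fiber, with stabilizer $\ZZ_{4n+1}$. The
vector $y$ is conjugate to an element of $\Pi$, so it is also fixed by a pair
of half-turns reversing the axis. After composing with an element of the
circle, this pair fixes $x$ as well. We obtain a single point $p_0$, with
dihedral group of order $2(4n+1)$.

Suppose next that $w \neq 0$. Using $G$, we make $w$ real and positive, so that
$u = v$, and then arrange that $u = v = e^{i\phi}$. The angles \eqref{angles}
are $0, 2\phi, 2\phi, 4\phi$, so $y$ is axial for the diagonal circle. By
\eqref{fixed},
\begin{align}
\mu(x) i = -(|y|^2 + |w|^2)\, i.
\end{align}
If $x$ were over the conic, its stabilizer would be the diagonal circle, and
this eigenvalue would be positive. So $x$ lies over $\RP^2$ and
$\mu(x) = \diag(-c,0,0)$. On the plane perpendicular to $i$ we then have
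$\mu(y) = -|w|^2$. This gives $|w|^2 = 2|y|^2$ and
$\mu(y) = |y|^2 \diag(1,-2,-2)$. In the plane fixed by the diagonal circle,
this has, up to scaling, two solutions $\pm y$, and both lie in $\Pi$. They are
fixed by the whole normalizer of the circle in the diagonal $\SU(2)$, so they
are inequivalent. The diagonal circle rotates the fiber containing $x$ through
$(2n+1)\theta$. As before, we obtain two points $p_{\pm}$, with dihedral groups
of order $2(2n+1)$.

Now we find the types. Let $T$ be the tangent space of the quotient orbifold.
As representations of the stabilizer,
\begin{align}
T_zY = T \oplus \HH \cdot \partial_r \oplus \HH \cdot \mathfrak{su}(2),
\qquad T_xX = TO_n \oplus \HH \cdot \partial_r,
\end{align}
and therefore
\begin{align}
\label{tangent}
T \oplus \mathfrak{su}(2) \oplus
\big(\mathfrak{sp}(1) \otimes \mathfrak{su}(2)\big)
\cong TO_n \oplus \HH^2 \oplus \HH.
\end{align}
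Let the generator of the cyclic subgroup act by $(\rho_\theta,\rho_{3\theta})$
at $p_0$, and by $(\rho_\theta,\rho_\theta)$ at $p_\pm$. By Lemma \ref{rank}
and \eqref{angles}, its rotation angles, in units of $\theta$ and up to sign,
are
\begin{align*}
\begin{array}{c|c|c|c|c}
 & TO_n & \HH^2 & \HH &
\mathfrak{su}(2) \oplus (\mathfrak{sp}(1) \otimes \mathfrak{su}(2)) \\ \hline
p_0 & 1,4 & 0,1,2,3 & 1,2 & 0,1,1,2,3,4 \\
p_\pm & 1,2 & 0,1,1,2 & 0,1 & 0,0,1,1,1,2
\end{array}
\end{align*}
In both cases \eqref{tangent} leaves the angles $1,2$ on $T$. The angle on
$\Lambda^2_+$ is $3$ at $p_0$ and $1$ at $p_\pm$. Since $3 \not\equiv \pm 1$
modulo an odd number greater than one, the types are those in Table
\ref{groups}.

Finally, we join $p_0$ to $p_\pm$. Let $y \in \Pi$ move so that $\lambda$ in
\eqref{circle} goes from $(3,0,0)$ to $(2,2,-1)$, with $\lambda_2$ increasing
from $0$ to $2$ and $\lambda_1 > \lambda_3$. Choose $w$ continuously so that
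$\mu(w) = \lambda_2 Q$, where $Q$ is the rotation about the second axis through
the angle $\kappa \in [0,\pi]$ with
\begin{align}
\cos \kappa = \frac{2\lambda_2 - 3}{3 - \lambda_2}.
\end{align}
The matrix $-\mu(y) - \mu(w) = \diag(\lambda) - \lambda_2 Q$ has zero second
row and column. The remaining block is nonzero, and its determinant is
\begin{align}
\lambda_1\lambda_3 - \lambda_2(\lambda_1+\lambda_3)\cos\kappa + \lambda_2^2 = 0,
\end{align}
because $\lambda_1+\lambda_3 = 3 - \lambda_2$ and
$\lambda_1\lambda_3 = -\lambda_2(3-\lambda_2)$. By Lemma \ref{rank}, this path
of rank one matrices lifts to a path $x$ in $X$. After scaling, $(x,y,w)$ is a
path in the level set from $p_0$ to one of $p_\pm$. Replacing $y$ by $-y$ gives
a path from $p_0$ to the other.
\end{proof}

We define $\cS_n$ to be the component of $\hat{\cS}$ lying over these three
points, and $M_n = \cS_n/\SO(3)$. This is a positive admissible orbifold. Its
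isolated elements all have odd order, and its local groups are generated by
reflections. For $n=1$, the cone $X$ is the hyperk\"ahler quotient of $\HH^3$
by ${\rm{U}}(1)$, which gives the description of $\cS_1$ stated in the
Introduction.

\section{Index comparison}

\begin{proof}[Proof of Theorem \ref{index}]
For an admissible orbifold, Kawasaki's theorem \cite{Kaw} writes $Ind_m(M)$ as
the sum of three terms. The first is the integral over $M$ of the usual index
density. The second is the integral over the orbifold of reflections of a
universal linear combination of the tangent and normal Euler forms. The third
is
\begin{align}
\label{isol}
\sum_p \frac{1}{|\Gamma_p|}
\sum_{\gamma \in \Gamma_p \ {\rm{isolated}}} L_m(\gamma),
\end{align}
where $L_m(\gamma)$ depends only on the conjugacy class of $\gamma$ in
$\SO(4)$. This defines $\alpha$ and $\beta$, and shows that the dihedral values
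are half of the cyclic ones.

The bundles $S^{2m+1}\Sb_+$ and $(m+1)\Sb_+$ have the same rank. So the index
density for $Ind_m - (m+1)Ind_0$ is a multiple of $p_1(\Lambda^2_+)$. Also, an
isolated element acting trivially on $\Lambda^2_+$ contributes nothing to this
difference. None of the terms involves the Einstein condition, so we may
evaluate them on complex surfaces with the complex orientation. There
$\Sb_+ = K^{1/2} \oplus K^{-1/2}$, and Serre duality gives
\begin{align}
\label{cplx}
Ind_m = \sum_{j=-m}^{m+1} \chi(K^j) = 2 \sum_{j=0}^m \chi(K^{-j}),
\qquad V = K^2.
\end{align}
For a smooth surface, Riemann-Roch now gives the terms $2V$ and $8V$ in
\eqref{i1} and \eqref{i2}.

For the reflection term, consider the involutions $(z_1,z_2) \mapsto (-z_1,z_2)$
and $(z_1,z_2) \mapsto (z_2,z_1)$ of $\CP^1 \times \CP^1$. Their fixed sets have
$(\chi(F), F\cdot F)$ equal to $(4,0)$ and $(2,2)$. Each has trace
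$(-1)^j(2j+1)$ on $H^0(K^{-j})$, so by \eqref{cplx} each has trace
$2(-1)^m(m+1)$ on the index of $D_m$. Half of this is the reflection term of
the quotient. These two examples determine both coefficients, and the
reflection term of $Ind_m(M)$ is
\begin{align}
\label{refl}
\frac{1}{4}(-1)^m (m+1) A(M).
\end{align}
This proves \eqref{i1} and \eqref{i2}.

Next, let $M$ be positive. Reflections fix totally geodesic surfaces, so
$A(M) \geq 0$ by \eqref{euler}. The operator $D_0$ is
$d \oplus d^* : \Omega^0 \oplus \Omega^2_+ \to \Omega^1$ up to constants, so
$Ind_0 = 1 - b_1 + b_2^+ = 1$ by Bochner's argument. The curvature of $\Sb_+$
is self-dual, and the Lichnerowicz formula gives
$D_1D_1^* = \nabla^*\nabla + R/4$. On the two summands of
$\Sb_+ \otimes S^3\Sb_+ = S^4\Sb_+ \oplus S^2\Sb_+$, it gives
\begin{align}
D_1^*D_1 = \Big(\nabla^*\nabla + \frac{R}{2}\Big) \oplus
\Big(\nabla^*\nabla - \frac{R}{6}\Big).
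\end{align}
The Hodge Laplacian on $\Lambda^2_+$ is $\nabla^*\nabla + R/3$. Thus $Ind_1$ is
the dimension of its eigenspace with eigenvalue $R/2$. The operator $d^*$ maps
this isomorphically onto the coclosed $1$-forms with the same eigenvalue. On a
compact Einstein space these are exactly the duals of the Killing fields. So
$Ind_1(M) = \dim \fg(M)$.

It remains to find the values \eqref{cplus} and \eqref{cminus}. The weighted
projective plane $\CP(1,2,k)$ has one point of type $(k;2)$, and one point with
group $\{\pm 1\}$, which contributes nothing. The bundles $K^{-j}$ have no
higher cohomology, and counting monomials gives
\begin{align}
K^2 = \frac{(k+3)^2}{2k}, \qquad h^0(K^{-1}) = \frac{k+9}{2}, \qquad
h^0(K^{-2}) = \frac{3k+23}{2}.
\end{align}
The second equation holds for $k \geq 5$ and the third for $k \geq 7$. By
\eqref{cplx}, formulas \eqref{i1} and \eqref{i2} become
\begin{align}
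k + 7 = k + 6 + \frac{9}{k} + \alpha(k;2), \qquad
4k + 28 = 4k + 24 + \frac{36}{k} + \beta(k;2),
\end{align}
which is \eqref{cplus}.

The positive orbifold $S^4/\ZZ_k$ with a point of type $(k;2)$ at one pole has
a point of type $(k;-2)$ at the other, and $V = 4/k$. For $k \geq 5$ we have
$\dim \fg = 2$, so
\begin{align}
0 = \frac{8}{k} + \alpha(k;2) + \alpha(k;-2).
\end{align}
For $k=3$ we have $\dim \fg = 4$, and $\alpha(3;2) = 0$ since this group acts
trivially on $\Lambda^2_+$. Both cases give $\alpha(k;-2) = -1 + 1/k$.

Finally, for $k \geq 9$ the plane $\CP(1,k-2,k)$ has points of types $(k;-2)$
and $(k-2;2)$, with
\begin{align}
K^2 = \frac{(2k-1)^2}{k(k-2)}, \qquad h^0(K^{-1}) = 5, \qquad
h^0(K^{-2}) = 14.
\end{align}
So \eqref{i2} reads
\begin{align}
34 = \Big(32 + \frac{36}{k-2} - \frac{4}{k}\Big)
+ \Big(4 - \frac{36}{k-2}\Big) + \beta(k;-2),
\end{align}
and the proof is complete.
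\end{proof}

We now compare the index on an orbifold with the index on a cover.

\begin{proposition}
\label{cover}
Let $M' \to M$ be a Galois covering, of degree $d$, of positive admissible
orbifolds.
\begin{enumerate}
\item If the local groups of $M'$ map isomorphically onto those of $M$, then
$d = 1$.
\item If $d$ is a power of two and all isolated elements of $M$ have odd order,
then $\sum \alpha$ for $M'$ is $d$ times $\sum \alpha$ for $M$, and
\begin{align}
\label{mult}
\dim \fg(M') + 2 = d \, (\dim \fg(M) + 2).
\end{align}
\end{enumerate}
\end{proposition}
\begin{proof}
In the first case all three of Kawasaki's terms are multiplied by $d$. But
$Ind_0(M') = Ind_0(M) = 1$.

In the second case, each isolated element of $\Gamma_p$ maps trivially to the
deck group. It therefore belongs to $\Gamma_{p'}$ for every $p'$ over $p$.
There are $d\,|\Gamma_{p'}|/|\Gamma_p|$ such points, so the sum \eqref{isol} is
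multiplied by $d$, as is the integral of the index density. By \eqref{refl},
the reflection terms cancel in $Ind_1 + 2\,Ind_0 = \dim \fg + 2$, and
\eqref{mult} follows.
\end{proof}

We will also need a bound on $V$. On a positive orbifold,
$V = \frac{1}{96\pi^2}\int R^2$, which equals $4$ for the round sphere. Bishop's
volume comparison, based at an orbifold point \cite{Bor}, gives
\begin{align}
\label{bishop}
0 < V(M) \leq \frac{4}{|\Gamma_p|} \quad \mbox{ for every } p \in M.
\end{align}

\section{Completion of proofs}

Throughout this section, put $k = 2n+1$ and $l = 4n+1$. These are coprime, and
$k \neq 5$ because $n \neq 2$. From Table \ref{groups}, Theorem \ref{index} and
\eqref{bishop}, the orbifold $M_n$ satisfies
\begin{align}
\label{data}
\sum_p \alpha(\Gamma_p) = \frac{1}{2}\alpha(l;2) + \alpha(k;-2)
= -\frac{1}{2} - \frac{9}{2l} + \frac{1}{k}, \qquad V(M_n) \leq \frac{2}{l}.
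\end{align}

\begin{proof}[Proof of Theorem \ref{main}]
A Killing field is determined by its value and covariant derivative at a point.
So for any orbifold $M$ and any $p \in M$, there is an injection
\begin{align}
\label{jet}
\fg(M) \hookrightarrow (\RR^4 \oplus \Lambda^2_+ \oplus \Lambda^2_-)^{\Gamma_p}.
\end{align}
At $p_0$, the generator of $\ZZ_l$ fixes no vector in $\RR^4$, and it acts on
each of $\Lambda^2_\pm$ as a rotation of order at least three. The reflections
conjugate this generator to its inverse, so they reverse both axes. Hence
$\fg(M_n) = 0$, and $\cS_n$ has no extra symmetries.

Let $\pi$ be the orbifold fundamental group of $M_n$, which is finite by Myers'
theorem, and let $\tilde{M}$ be the universal orbifold cover. Suppose that
$\pi \neq 1$. By the first part of Proposition \ref{cover}, $\pi$ is normally
generated by the images of the local groups. These groups are generated by
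involutions, so $\pi$ has even order. Let $P$ be a Sylow $2$-subgroup.

We first consider the case $|P| = 2$. Then $\pi$ has a subgroup of index two,
because an involution acts on $\pi$ by left translation as an odd permutation.
Let $M'$ be the corresponding double cover of $M_n$. By \eqref{mult}, we have
$\dim \fg(M') = 2$. On the other hand, \eqref{i1}, \eqref{data} and the
inequality $A(M') \geq 0$ give
\begin{align}
\dim \fg(M') \leq 2 + \frac{8}{l}
+ 2\Big(-\frac{1}{2} - \frac{9}{2l} + \frac{1}{k}\Big)
= 1 - \frac{1}{l} + \frac{2}{k} < 2.
\end{align}
This is a contradiction.

Now suppose that $|P| \geq 4$. Applying \eqref{mult} to
$\tilde{M} \to \tilde{M}/P$ shows that $\dim \fg(\tilde{M}) + 2$ is divisible
by $4$ and is at least $8$. Every nontrivial element of a local group of
$\tilde{M}$ is a reflection, or is isolated and acts nontrivially on
$\Lambda^2_+$. In either case its fixed space in
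$\RR^4 \oplus \Lambda^2_+ \oplus \Lambda^2_-$ has dimension at most four. Since
$\dim \fg(\tilde{M}) \geq 6$, it follows from \eqref{jet} that $\tilde{M}$ is a
smooth manifold. It is therefore $S^4$ or $\overline{\CP}^2$ \cite{Hit81, FK}.
The latter has $\dim \fg + 2 = 10$, so $\tilde{M} = S^4$.

The local group at $p_+$ now injects into $\pi \subset \SO(5)$, and provides an
element $\gamma$ of order $k$. The fixed points of $\gamma$ are isolated. They
are thus two antipodal points, at which the actions of $\langle\gamma\rangle$
are orientation-reversing conjugate. As $k$ and $l$ are coprime, both points
lie over $\{p_+,p_-\}$, so both actions have type $(k;-2)$. This requires
$2 \equiv (-2)^{\pm 1}$ mod $k$, that is, $k=5$, which has been excluded. We
conclude that $\pi = 1$.

By the homotopy sequence of $\cS_n \to M_n$, the group $\pi_1(\cS_n)$ is
generated by the image of $\pi_1(\SO(3))$. If it were nontrivial, $\Sp(1)$
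would act on the double cover of $\cS_n$, with $-1$ as the deck transformation.
Take a half-turn in $\SO(3)$ which fixes a point of $\cS_n$. One of its two
lifts to $\Sp(1)$ fixes a point of the double cover. The square of this lift is
$-1$, which has no fixed points. So $\cS_n$ is simply connected.

Having no extra symmetries, $\cS_n$ is not the round sphere. By Tanno's theorem
\cite{Tan}, every Killing field of $\cS_n$ is then the sum of an extra symmetry
or zero and an element of $\mathfrak{sp}(1)$. The identity component of the
isometry group is therefore $\SO(3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{types}]
Since $n \geq 4$, we have $k \geq 9$ and $l \geq 17$. By \eqref{i2}, the number
\begin{align}
8V(M_n) + \frac{1}{2}\beta(l;2) + \beta(k;-2)
= 8V(M_n) - \Big(\frac{18}{l} - \frac{4}{k}\Big)
\end{align}
is an integer. By \eqref{data}, $0 < 8V(M_n) \leq 16/l < 1$. The term in
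parentheses equals $(20n+14)/kl$, which also lies strictly between $0$ and $1$.
So the integer is zero, and $V(M_n) = (10n+7)/4kl$.

Let $p \geq 7$ be a prime dividing $10n+7$. The identities $(10n+7) - 5k = 2$
and $2(10n+7) - 5l = 9$ show that $p$ does not divide $2kl$. With coefficients
in $\ZZ_{(p)}$, the orbifold $M_n$ is then an oriented homology manifold, and
$\cS_n \to M_n$ has the Gysin sequence of a $3$-sphere bundle with Euler class
a unit multiple of $p_1(\Lambda^2_+)$. The portion
\begin{align}
H^0(M_n;\ZZ_{(p)}) \longrightarrow H^4(M_n;\ZZ_{(p)})
\longrightarrow H^4(\cS_n;\ZZ_{(p)})
\end{align}
shows that the last group contains $\ZZ_{(p)}/(10n+7)\ZZ_{(p)}$, which is a
nonzero finite $p$-group.

Every prime $p \geq 7$ divides $10n+7$ for some $n \geq 4$ with
$n \not\equiv 2$ mod $3$. A closed manifold has torsion at only finitely many
primes, so infinitely many homotopy types occur.
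\end{proof}

\begin{proof}[Proof of Corollary \ref{sympl}]
Choose one of the complex structures on the cone over $\cS_n$. With the vertex
added, this cone is a normal affine variety \cite{BG08}. Its smooth locus has a
holomorphic symplectic form of weight two, so the vertex is an isolated
symplectic singularity \cite{Bea}. The link is $\cS_n$, which is simply
connected, and by Theorem \ref{types} there are infinitely many distinct
singularities among these.

If a holomorphic vector field preserves the symplectic form and commutes with
the $\CC^*$-action, then it has a Hamiltonian function of weight two. Such
functions are the sections of the contact line bundle on the twistor space of
$M_n$, and these form the complexification of $\fg(M_n)$ \cite{Sal, BG08}. This
is zero by Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{BBFJLS}

\bibitem[Bea]{Bea} A. Beauville, \emph{Symplectic singularities}, Invent. Math.
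\textbf{139} (2000), 541--549.

\bibitem[BBFJLS]{BBFJLS} G. Bellamy, C. Bonnaf\'e, B. Fu, D. Juteau, P. Levy,
and E. Sommers, \emph{A new family of isolated symplectic singularities with
trivial local fundamental group}, Proc. Lond. Math. Soc. \textbf{126} (2023).

\bibitem[Bes]{Besse} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[Bie]{Bie} R. Bielawski, \emph{Complete hyper-K\"ahler $4n$-manifolds
with a local tri-Hamiltonian $\RR^n$-action}, Math. Ann. \textbf{314} (1999),
505--528.

\bibitem[Bor]{Bor} J. E. Borzellino, \emph{Orbifolds of maximal diameter},
Indiana Univ. Math. J. \textbf{42} (1993), 37--53.

\bibitem[BLSS]{BLSS} A. Bourget, Q. Lamouret, S. M. Soys\"uren, and
M. Sperling, \emph{Classifying isolated symplectic singularities via 3d
$\mathcal{N}=4$ Coulomb branches}, preprint, 2024.

\bibitem[BG99]{BG99} C. P. Boyer and K. Galicki, \emph{$3$-Sasakian manifolds},
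Surveys in Differential Geometry VI, Int. Press, 1999, 123--184.

\bibitem[BG08]{BG08} C. P. Boyer and K. Galicki, \emph{Sasakian geometry},
Oxford University Press, 2008.

\bibitem[BGM]{BGM} C. P. Boyer, K. Galicki, and B. M. Mann, \emph{The geometry
and topology of $3$-Sasakian manifolds}, J. Reine Angew. Math. \textbf{455}
(1994), 183--220.

\bibitem[BGMR]{BGMR} C. P. Boyer, K. Galicki, B. M. Mann, and E. G. Rees,
\emph{Compact $3$-Sasakian $7$-manifolds with arbitrary second Betti number},
Invent. Math. \textbf{131} (1998), 321--344.

\bibitem[BGP]{BGP} C. P. Boyer, K. Galicki, and P. Piccinni, \emph{$3$-Sasakian
geometry, nilpotent orbits, and exceptional quotients}, Ann. Global Anal. Geom.
\textbf{21} (2002), 85--110.

\bibitem[CS]{CS} D. M. J. Calderbank and M. A. Singer, \emph{Toric self-dual
Einstein metrics on compact orbifolds}, Duke Math. J. \textbf{133} (2006),
237--258.

\bibitem[FK]{FK} T. Friedrich and H. Kurke, \emph{Compact four-dimensional
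self-dual Einstein manifolds with positive scalar curvature}, Math. Nachr.
\textbf{106} (1982), 271--299.

\bibitem[GL]{GL} K. Galicki and H. B. Lawson, \emph{Quaternionic reduction and
quaternionic orbifolds}, Math. Ann. \textbf{282} (1988), 1--21.

\bibitem[GWZ]{GWZ} K. Grove, B. Wilking, and W. Ziller, \emph{Positively curved
cohomogeneity one manifolds and $3$-Sasakian geometry}, J. Differential Geom.
\textbf{78} (2008), 33--111.

\bibitem[Hit81]{Hit81} N. J. Hitchin, \emph{K\"ahlerian twistor spaces}, Proc.
London Math. Soc. \textbf{43} (1981), 133--150.

\bibitem[Hit96]{Hit96} N. J. Hitchin, \emph{A new family of Einstein metrics},
Manifolds and geometry (Pisa, 1993), Cambridge Univ. Press, 1996, 190--222.

\bibitem[HLW]{HLW} Z. Hu, K. Liu, and X. Wan, \emph{Transverse rational curves
and the LeBrun--Salamon conjecture}, arXiv:2610.10410.

\bibitem[Kaw]{Kaw} T. Kawasaki, \emph{The index of elliptic operators over
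$V$-manifolds}, Nagoya Math. J. \textbf{84} (1981), 135--157.

\bibitem[LS]{LS} C. LeBrun and S. Salamon, \emph{Strong rigidity of positive
quaternion-K\"ahler manifolds}, Invent. Math. \textbf{118} (1994), 109--132.

\bibitem[LV13]{LV13} M. T. Lock and J. A. Viaclovsky, \emph{An index theorem
for anti-self-dual orbifold-cone metrics}, Adv. Math. \textbf{248} (2013),
698--716.

\bibitem[LV15]{LV15} M. T. Lock and J. A. Viaclovsky, \emph{Anti-self-dual
orbifolds with cyclic quotient singularities}, J. Eur. Math. Soc. \textbf{17}
(2015), 2805--2841.

\bibitem[Nam]{Nam} Y. Namikawa, \emph{A remark on isolated symplectic
singularities with trivial local fundamental groups}, preprint, 2023.

\bibitem[Sal]{Sal} S. Salamon, \emph{Quaternionic K\"ahler manifolds}, Invent.
Math. \textbf{67} (1982), 143--171.

\bibitem[Tan]{Tan} S. Tanno, \emph{On the isometry groups of Sasakian
manifolds}, J. Math. Soc. Japan \textbf{22} (1970), 579--590.

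\bibitem[Via]{Via} J. A. Viaclovsky, \emph{An index theorem on anti-self-dual
orbifolds}, Int. Math. Res. Not. (2013), no. 17, 3911--3930.

\end{thebibliography}

\end{document}
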